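\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\DT}{\mathsf{DT}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\im}{Im}

\begin{document}
\baselineskip=15pt
\parskip=4pt

\title[Curves on abelian threefolds]
{Finiteness and enumeration of curves on abelian threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

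\begin{abstract}
We determine all curves in a class of type $(1,1,d)$ on a general
abelian threefold, for every $d$. Each effective cycle in the class
is a nonsingular connected curve whose only infinitesimal
deformations are translations. The number of translation classes of
genus $g$ is the coefficient of $\xi^{g-2}q^d$ in
$\prod_{n\geq 1}\big(1+\xi q^n(1-q^n)^{-2}\big)^2$.
Hence the Jacobi form which governs the virtual theory of Bryan,
Oberdieck, Pandharipande, and Yin counts actual curves in every genus.

As consequences, we identify the moduli spaces of stable maps and
stable pairs in these classes, count the genus $4$ curves in all
classes, and find the degree of the Prym map from covers of elliptic
curves to $(1,1,d)$-polarized abelian threefolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Virtual and actual curves}
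Let $X$ be a complex abelian threefold, and let $\beta\in H_2(X,\BZ)$
be a non-degenerate curve class. The class corresponds to a
polarization $\widehat\beta$ of the dual $\widehat X$. The type
\[ (d_1,d_2,d_3)\,,\qquad d_1\,|\,d_2\,|\,d_3\,, \]
of $\widehat\beta$ is called the {\em type} of $\beta$. Pairs
$(X,\beta)$ of a given type have an irreducible moduli space of
dimension $6$. A property holds for {\em general} $(X,\beta)$ if it
holds on a dense Zariski open subset.

In every genus $g$, the curves of class $\beta$ modulo translation
have expected dimension $0$. Bryan, Oberdieck, Pandharipande, and Yin
\cite{BOPY} defined virtual counts $\mathsf N_{g,\beta}$ and
conjectured their values. The basic case is
\begin{equation}\label{bopy}
\sum_{d\geq 0}\sum_{g\geq 2}\mathsf N_{g,(1,1,d)}u^{2g-2}q^d
=(y+2+y^{-1})\prod_{n\geq 1}
\frac{(1+yq^n)^2(1+y^{-1}q^n)^2}{(1-q^n)^4}
\end{equation}
with $y=-e^{\sqrt{-1}u}$. Their multiple cover rule reduces all other
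types to this one. The classes of type $(1,1,d)$ are exactly those
which are not pulled back along an isogeny of degree greater than $1$,
see Lemma~\ref{pullback}. They play the role that primitive classes
play on a $K3$ surface.

A virtual count does not tell whether the curves are finite in number,
whether they are nonsingular, or how many there are. On threefolds
with trivial canonical bundle such questions are usually very hard.
The best known instance is Clemens' conjecture on rational curves in
quintics. We answer them here for the classes in \eqref{bopy}, with no
restriction on genus or degree.

\subsection{The main result}
Define non-negative integers $\nn_{g,d}$ by
\begin{equation}\label{defn}
1+\sum_{d\geq 1}\sum_{g\geq 3}\nn_{g,d}\,\xi^{g-2}q^d
=\prod_{n\geq 1}\bigg(1+\xi\,\frac{q^n}{(1-q^n)^2}\bigg)^2\,,
\end{equation}
and set $\nn_{g,d}=0$ for $g\leq 2$.

\begin{thm}\label{main}
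Let $d\geq 1$, and let $(X,\beta)$ be general of type $(1,1,d)$.
\begin{enumerate}
\item[(i)] Every effective $1$-cycle of class $\beta$ is a nonsingular
connected curve with multiplicity $1$.
\item[(ii)] Every such curve $C$ satisfies $H^0(C,N_{C/X})=T_0X$, and
no non-zero translation preserves $C$.
\item[(iii)] Up to translation, there are finitely many curves of
class $\beta$. Exactly $\nn_{g,d}$ of them have genus $g$.
\end{enumerate}
\end{thm}

If we multiply \eqref{defn} by $\xi$ and substitute
\[ \xi=\big(2\sin(u/2)\big)^2=y+2+y^{-1}\,, \]
we obtain the right side of \eqref{bopy}. The $\nn_{g,d}$ are therefore
the Gopakumar-Vafa numbers attached to \eqref{bopy}, and
Theorem~\ref{main} says that all of them are enumerative. The first
values are listed in Table~\ref{tab}.

\begin{table}[ht]
\begin{tabular}{|c|ccccccccc|}
\hline
$g\,\backslash\, d$ & 1&2&3&4&5&6&7&8&9\\
\hline
3 & 2&6&8&14&12&24&16&30&26\\
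4 & 0&1&8&23&56&100&176&275&392\\
5 & 0&0&0&2&12&46&128&294&620\\
6 & 0&0&0&0&0&1&8&39&128\\
7 & 0&0&0&0&0&0&0&0&2\\
\hline
\end{tabular}
\vspace{6pt}
\caption{The number $\nn_{g,d}$ of genus $g$ curves of type $(1,1,d)$
on a general abelian threefold, up to translation.}\label{tab}
\end{table}

For the proof, we let $X$ degenerate to a $\BC^*$-extension of the
Jacobian $A$ of a genus $2$ curve $B$. Near the limit, an infinite
cyclic cover of $X$ maps to $A$, and the deck transformation covers
translation by a point $a$. The limit of a curve of class $\beta$ is
usually non-reduced. The key observation is that its {\em local}
projections to $A$ are reduced: they consist of at most two branches
of the nodal configuration $\bigcup_{j}(B+ja)$. The curve can thus be
recovered from the configuration by smoothing some of the nodes. The
$n$-th factor of \eqref{defn} is the contribution of the two points of
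$B\cap(B+na)$. No virtual class enters the argument.

\subsection{Consequences}

\subsubsection{Existence and bounds}
An irreducible curve of geometric genus $g$ and class $\beta$ is
{\em isolated} if its normalization is an isolated point of the
quotient $\Mbar_g(X,\beta)/X$ of the space of stable maps.

\begin{cor}\label{genera}\leavevmode
\begin{enumerate}
\item[(i)] A general $(X,\beta)$ of type $(1,1,d)$ carries a curve of
genus $g$ and class $\beta$ if and only if
\[ 3\leq g\leq 1+\sqrt{4d+1}\,. \]
For $d=k(k+1)$, the curve of genus $2k+2$ is unique up to translation.
\item[(ii)] A general $(X,\beta)$ of any type $(d_1,d_2,d_3)$ carries
isolated curves of class $\beta$ of every geometric genus
$3\leq g\leq 1+\sqrt{4d_3+1}$.
\item[(iii)] Every $(X,\beta)$ of type $(1,1,d)$ carries at most
$\nn_{g,d}$ isolated curves of geometric genus $g$ and class $\beta$,
up to translation.
\end{enumerate}
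\end{cor}

\subsubsection{Stable maps and stable pairs}
Let $P_n(X,\beta)$ be the moduli space of stable pairs \cite{PT}, and
let $\DT_{n,\beta}$ be the reduced Donaldson-Thomas invariant of
\cite{BOPY}. For a nonsingular projective variety $M$, we write
\[ E(M)=\sum_{i,j}(-1)^{i+j}h^{i,j}(M)\,t_1^it_2^j\,. \]

\begin{thm}\label{moduli}
Let $(X,\beta)=(X_d,\beta_d)$ be general of type $(1,1,d)$. Let $C$ run
over representatives of the translation classes of curves of class
$\beta$.
\begin{enumerate}
\item[(i)] There are $X$-equivariant isomorphisms
\begin{align*}
\Mbar_g(X,\beta)&\cong\bigsqcup_C X\times\Mbar_g(C,1)\,,\\
P_n(X,\beta)&\cong\bigsqcup_C X\times\Sym^{n+g(C)-1}(C)\,.
\end{align*}
\item[(ii)] With $\xi=y^{-1}(1-t_1y)(1-t_2y)$,
\begin{multline*}
\qquad\sum_{d\geq 1}\sum_{n\in\BZ}E\big(P_n(X_d,\beta_d)/X_d\big)\,y^nq^d\\
=\frac{y\,\xi^2}{(1-y)(1-t_1t_2y)}
\bigg(\prod_{m\geq 1}\Big(1+\frac{\xi q^m}{(1-q^m)^2}\Big)^2-1\bigg).
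\end{multline*}
\item[(iii)] With $y=-e^{\sqrt{-1}u}$,
\[ \sum_g\mathsf N_{g,\beta}\,u^{2g-2}
=\sum_g\nn_{g,d}\big(2\sin(u/2)\big)^{2g-2}
=\sum_n\DT_{n,\beta}\,y^n\,. \]
\end{enumerate}
\end{thm}

Part (iii) gives the terms of \eqref{bopy} with $d\geq1$, and the
correspondence of \cite[Conjecture B]{BOPY} for these $(X,\beta)$. Both
hold curve by curve. The Donaldson-Thomas evaluation was already known,
see Section~\ref{earlier}.

\subsubsection{Genus 4}
In genus $4$, Theorem~\ref{main} controls all curve classes. Let
$K(\widehat\beta)$ be the kernel of the isogeny $\widehat X\to X$
defined by $\widehat\beta$, with its commutator pairing. Set
$\pp(1)=0$ and
\[ \pp(e)=\frac{2e-3}{3}\,e^2\prod_{\ell|e}\big(1-\ell^{-2}\big)
\qquad\text{for } e\geq 2\,, \]
where $\ell$ runs over primes.

\begin{thm}\label{four}\leavevmode
\begin{enumerate}
\item[(i)] Let $(X,\beta)$ be general of any type. Up to translation,
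the number of irreducible curves of geometric genus $4$ and class
$\beta$ is
\[ \sum_{e\geq 2}\pp(e)\cdot\#\big\{H\subset K(\widehat\beta)
\text{ isotropic}\ \big|\ H^\perp/H\cong(\BZ/e)^2\big\}\,. \]
\item[(ii)] Let $d\geq 3$. Consider degree $d$ maps from genus $4$
curves to genus $1$ curves which are surjective on $H_1$. A general
$(1,1,d)$-polarized abelian threefold is the Prym variety of exactly
$\pp(d)/2$ such maps, up to isomorphism.
\end{enumerate}
\end{thm}

For $d=3,4,5,6$, the Prym map thus has degree $4,10,28,36$.

\subsection{Earlier work}\label{earlier}
Actual curve counts on abelian threefolds were known in genus $3$, by
the lattice method of Debarre \cite{D}, G\"ottsche \cite{G}, and
Lange-Sernesi \cite{LS}, see \cite[Section 7.4]{BOPY}. Halle and Rose
\cite{HR} gave a tropical version. In genus $4$, Kanev \cite{K1,K2}
proved dominance of the Prym map for $d\leq 4$, and Marcucci and
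Naranjo \cite{MN} proved birationality for $d=2$, which is the entry
$\nn_{4,2}=1$. The infinitesimal calculation of Colombo and Pirola
\cite{CP} yields some rigid curves in each genus, without control of
the class.

The Jacobi form \eqref{bopy} was predicted by Maldacena, Moore, and
Strominger \cite{MMS}. On the sheaf side, it was obtained in
\cite{BOPY} under a conjecture on the Behrend function, and
unconditionally by Oberdieck and Shen \cite{OS1,OS2}. These
calculations take place on the product of a surface and an elliptic
curve, where the curves are reducible and move in large families.
Recent progress on the virtual theory includes the multiple cover
formula for abelian surfaces \cite{BC,OP} and invariants of families
\cite{O}. We do not treat the multiple cover conjecture for threefolds.

The model for Theorem~\ref{main} is the theorem of Chen \cite{Chen}
that rational curves in the primitive class of a general $K3$ surface
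are nodal, which makes the Yau-Zaslow formula enumerative. Our
degeneration is Mumford's \cite{Mum}. Its analogue for surfaces has
been applied to curves by Knutsen, Lelli-Chiesa, and Mongardi
\cite{KLM} and by Blomme and Carocci \cite{BC}. The square root of
\eqref{defn} is the generating series of MacMahon's divisor sums. It was
related to theta functions, and to hyperelliptic curves on abelian
surfaces, by Andrews and Rose \cite{AR}.

\subsection{Plan of the paper}
Section~\ref{sec1} sets up the degeneration. In Section~\ref{sec2}, we
construct $\nn_{g,d}$ rigid maps of genus $g$ by solving period
equations. In Section~\ref{sec3}, we show that these maps are
embeddings and account for all cycles of class $\beta$, and we deduce
Theorem~\ref{main}. Section~\ref{sec4} contains the proofs of the
consequences. It ends with two examples showing that finiteness can
fail if either the generality of $X$ or the condition on the type is
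dropped.

\section{Abelian threefolds}\label{sec1}

\subsection{Overview}
We characterize the classes of type $(1,1,d)$, choose coordinates on
their moduli space, and describe the degeneration. Our reference for
abelian varieties is \cite{BL}. We use the abbreviation
$\ee(z)=\exp(2\pi\sqrt{-1}\,z)$.

\subsection{Curve classes}
For $X=\BC^3/\Lambda$, we identify $H_2(X,\BZ)$ with
$\wedge^2\Lambda$. If $f:C\to X$ is a map from a nonsingular curve and
$\alpha_k,\alpha'_k$ is a symplectic basis of $H_1(C,\BZ)$, then
\begin{equation}\label{class}
f_*[C]=\sum_k f_*\alpha_k\wedge f_*\alpha'_k\,.
\end{equation}

\begin{lemma}\label{pullback}
A non-degenerate curve class $\beta$ has type $(1,1,d)$ for some $d$ if
and only if it is not the pull-back of an integral class along an
isogeny $X\to X'$ of degree greater than $1$. In that case, no non-zero
translation preserves an irreducible curve of class $\beta$.
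\end{lemma}

\begin{proof}
It suffices to consider isogenies of prime degree $\ell$. The lattice
of $X'$ is then $\Lambda'=\Lambda+\BZ v/\ell$ for a primitive
$v\in\Lambda$, and the image of the pull-back is
\[ \ell\cdot\wedge^2\Lambda'=v\wedge\Lambda+\ell\cdot\wedge^2\Lambda\,. \]
The class $\beta$ lies in such a subgroup exactly when its rank modulo
$\ell$ is at most $2$, that is, when $\ell\,|\,d_2$.

An irreducible curve of non-degenerate class has finite stabilizer in
$X$. The curve is the preimage of its quotient by the stabilizer, which
proves the last claim.
\end{proof}

\subsection{Period matrices}
Fix $d\geq 1$. Let $\tau\in\BH_2$, $a\in\BC^2$, and $s\in\BC$ satisfy
\begin{equation}\label{siegel}
\begin{pmatrix}\tau& da\\ da^{T}& ds\end{pmatrix}\in\BH_3\,,
\end{equation}
where $\BH_k$ is the Siegel upper half space. For fixed $(\tau,a)$, the
condition defines an upper half plane in $s$. Let
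$e_1,e_2,e_3,e'_1,e'_2,e'_3\in\BC^3$ be the columns of
\[ \begin{pmatrix}1_2&0&\tau&a\\ 0&1&da^{T}&s\end{pmatrix}, \]
and let $\Lambda$ be the lattice they span. We set
\[ X_s=\BC^3/\Lambda\,,\qquad
\beta=e_1\wedge e'_1+e_2\wedge e'_2+d\,e_3\wedge e'_3\,. \]
Condition \eqref{siegel} expresses the Riemann relations for
$\widehat\beta$. Hence $(X_s,\beta)$ has type $(1,1,d)$, and every pair
of this type arises for some $(\tau,a,s)$.

Write $(z,z_3)=(z_1,z_2,z_3)$ for the coordinates of $\BC^3$. Let
\[ A=\BC^2/(\BZ^2+\tau\BZ^2)\,, \]
and let $\theta$ be the constant K\"ahler form on $\BC^2$ representing
the principal polarization of $A$. We identify $H_1(A,\BZ)$ with the
span of $e_1,e_2,e'_1,e'_2$. Although $X_s$ does not map to $A$, the
pull-back of $\theta$ to $\BC^3$ descends to $X_s$. Since $z$ vanishes
on $e_3$,
\begin{equation}\label{two}
\int_\beta\theta=2\,.
\end{equation}

\subsection{Translates of a genus 2 curve}
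We call $(\tau,a)$ {\em admissible} if the following conditions hold:
\begin{enumerate}
\item[(A1)] the N\'eron-Severi group of $A$ is $\BZ\theta$, so that $A$
is the Jacobian of a nonsingular genus $2$ curve $B\subset A$ of class
$\theta$,
\item[(A2)] the image of $a$ in $A$ has infinite order, the curves
$B+ja$ for $j\in\BZ$ meet pairwise transversally, and no three of them
have a common point.
\end{enumerate}

\begin{lemma}\label{dense}
Admissible pairs are dense in $\BH_2\times\BC^2$.
\end{lemma}

\begin{proof}
Condition (A1) holds for very general $\tau$. Fix such a $\tau$. We show
that (A2) holds for very general $a\in A$.

The curves $B$ and $B+na$ are transverse when $na$ is a regular value
of the difference map $B\times B\to A$. For $n\neq 0$, this excludes a
proper closed set of points $a$.

For $0<n<n'$, the set of $a$ for which
\[ B\cap(B+na)\cap(B+n'a)\neq\emptyset \]
is Zariski closed. Suppose it is all of $A$. Choose a linear form $l$
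on $\BC^2$ such that $dl|_B$ has simple zeros, and a non-zero vector $v$
in its kernel. Take $a=\epsilon v$ with $\epsilon\to 0$. We obtain
three distinct points $x$, $x-n\epsilon v$, $x-n'\epsilon v$ of $B$
which converge, along a subsequence, to a single point. The local
function $l|_B$ takes the same value at all three. Hence $dl|_B$ has a
multiple zero at the limit point, a contradiction.
\end{proof}

Until Section~\ref{proofmain}, we fix an admissible pair. For
$n\geq 1$, let
\[ \mathcal P_n=\{(p,p')\in B\times B\ |\ p'-p=na\}\,,\qquad
\mathcal P=\bigsqcup_{n\geq 1}\mathcal P_n\,. \]
Since $B^2=2$, each $\mathcal P_n$ has two elements. For
$i\in\mathcal P$, we write $i=(p_i,p'_i)$ and define $n_i$ by
$i\in\mathcal P_{n_i}$. We have $p_i\in B\cap(B-n_ia)$ and
$p'_i\in B\cap(B+n_ia)$. By (A2), all of the points $p_i,p'_i$ for
$i\in\mathcal P$ are distinct.

\subsection{The degeneration}\label{degen}
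Consider the complex linear form
\[ \lambda(z)=d\,(\im a)^{T}(\im\tau)^{-1}z\,. \]
The function $z_3-\lambda(z)$ is real on $e_1,e_2,e'_1,e'_2$. Put
\[ w=\ee\big(z_3-\lambda(z)\big)\,,\qquad t=\ee\big(s-\lambda(a)\big)\,. \]
Then $X_s$ is the quotient of $\BC^2\times\BC^*$ by $\Lambda/\BZ e_3$.
The subgroup $H_1(A,\BZ)$ acts by translations of $z$ and rotations of
$w$, and $e'_3$ acts by
\[ \psi(z,w)=(z+a,tw)\,. \]

Let $\CT\to\Delta=\{|t|<1\}$ be the nonsingular surface with charts
$(w/t^j,\,t^{j+1}/w)$ for $j\in\BZ$. Its fiber over $t\neq 0$ is
$\BC^*$, and its fiber over $0$ is an infinite chain of projective
lines. The rotations of $w$ and the map $w\mapsto tw$ extend to $\CT$.
The latter shifts the chain by one step, and the quotient by it is the
Tate family of elliptic curves. Following \cite{Mum}, define
\[ \CY=(\BC^2\times\CT)/H_1(A,\BZ)\,,\qquad \CX=\CY/\psi^{\BZ}\,. \]
The coordinate $z$ induces a holomorphic map
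\[ \pi:\CY\to A\,,\qquad \pi\circ\psi=\pi+a\,. \]
For $t\neq 0$, the fiber $\CY_t$ is a $\BC^*$-bundle over $A$. The fiber
$\CY_0$ is an infinite chain of $\BP^1$-bundles over $A$.

The map $\CY\to\CT/S^1$ is proper and equivariant for the shift. Hence
$\psi$ acts freely and properly discontinuously, and $\CX$ is a complex
manifold which is proper over $\Delta$. Its fiber over $t\neq 0$ is
$X_s$.

The Tate family carries a K\"ahler form $\rho$, which we make rotation
invariant by averaging. Then $\theta+\rho$ descends to a K\"ahler form
on $\CX$. Its integral over $\beta$ is independent of $s$.

\section{Construction of curves}\label{sec2}

\subsection{Overview}
A {\em weighted set of degree} $d$ is a finite subset
$I\subset\mathcal P$ with positive integers $m=(m_i)_{i\in I}$ such that
\[ \sum_{i\in I}m_in_i=d\,. \]
There are finitely many of these. For $\im s\gg 0$, we attach to each
of them $\prod_i m_i$ maps of genus $2+|I|$ to $X_s$. Since
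$|\mathcal P_n|=2$ and $\sum_{m\geq1}mq^{mn}=q^n/(1-q^n)^2$, we have
\begin{equation}\label{sum}
\nn_{g,d}=\sum_{\substack{(I,m)\text{ of degree }d\\ |I|=g-2}}
\ \prod_{i\in I}m_i\,.
\end{equation}

\subsection{Periods near a nodal curve}\label{periods}
For a finite subset $I\subset\mathcal P$, let $B_I$ be the stable curve
of genus $2+|I|$ obtained from $B$ by gluing $p_i$ to $p'_i$ for all
$i\in I$. Let $(M_I,0)$ be the base of its Kuranishi family, with
fibers $C_\mu$. The germ $M_I$ is nonsingular of dimension $3+3|I|$. Let
$c_i$ be an equation of the divisor along which the node $i$ persists.

For each $i$, choose a path in $B$ from $p_i$ to $p'_i$ along which
\begin{equation}\label{path}
\int_{p_i}^{p'_i}dz=n_ia\quad\text{in }\BC^2\,.
\end{equation}
Such a path exists because $H_1(B,\BZ)=H_1(A,\BZ)$, and it closes up to
a loop in $B_I$. If $C_\mu$ is nonsingular, the specialization map
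\[ H_1(C_\mu,\BZ)\to H_1(B_I,\BZ) \]
is surjective, and the vanishing cycles $\gamma_i$ form a basis of its
kernel. Lift $e_j,e'_j\in H_1(B,\BZ)$ to $\alpha_j,\alpha'_j$ for
$j=1,2$, and lift the loops to classes $\gamma'_i$. After orienting the
$\gamma_i$ and correcting the lifts by vanishing cycles, we have a
symplectic basis
\[ (\alpha_j,\gamma_i\,;\,\alpha'_j,\gamma'_i)\,. \]
Monodromy changes $\gamma'_i$ by multiples of $\gamma_i$ and fixes the
other elements.

Let $\omega_j,\eta_i$ be the holomorphic differentials dual to
$\alpha_j,\gamma_i$. The period matrix is symmetric, with blocks
\[ T_{jk}=\int_{\alpha'_k}\omega_j\,,\qquad
b_i=\int_{\gamma'_i}(\omega_1,\omega_2)\in\BC^2\,,\qquad
S_{ik}=\int_{\gamma'_i}\eta_k\,. \]
We recall its classical behavior at the boundary, see
\cite[Chapter III]{Fay}.
\begin{itemize}
\item The forms $\omega_j,\eta_i$ extend over $M_I$ to sections of the
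relative dualizing sheaf.
\item The functions $T$, $b_i$, and $S_{ik}$ for $i\neq k$ are
holomorphic on $M_I$, and $\ee(S_{ii})$ is $c_i$ times a unit.
\item Where all $c_i$ vanish, $\omega_1,\omega_2$ are the normalized
differentials of the normalization, $T$ is its period matrix, and $b_i$
is the integral of $(\omega_1,\omega_2)$ between the two preimages of
the node $i$.
\end{itemize}
In particular, $T(0)=\tau$ and $b_i(0)=n_ia$.

\begin{lemma}\label{coords}
The three entries of $T$, together with the $b_i$ and the $c_i$, form a
coordinate system on $M_I$.
\end{lemma}

\begin{proof}
The $c_i$ are part of a coordinate system. Their common zero locus is
the deformation space of the pointed curve $(B,(p_i,p'_i)_{i\in I})$.
In genus $2$, the map
\[ \Sym^2H^0(B,K_B)\to H^0(B,K_B^2) \]
is an isomorphism, so $T$ gives coordinates on the deformation space of
$B$. With $B$ fixed, $b_i$ is the difference map near $(p_i,p'_i)$. It
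is a local isomorphism because $B$ and $B+n_ia$ are transverse at
$p'_i$.
\end{proof}

\subsection{Standard maps}
Let $(I,m)$ be a weighted set of degree $d$. Consider the following
equations on $M_I$:
\begin{equation}\label{eqs}
T=\tau\,,\qquad b_i=n_ia\,,\qquad
\ee\Big(\sum_{k\in I}S_{ik}m_k\Big)=\ee(n_is)\qquad(i\in I)\,.
\end{equation}
The left side of the last equation is $c_i^{m_i}$ times a unit. After
absorbing an $m_i$-th root of the unit into $c_i$, the equation reads
\[ c_i^{m_i}=\ee(n_is)\,. \]
By Lemma~\ref{coords}, in a fixed small neighborhood of $0$ and for
$\im s\gg 0$, the system \eqref{eqs} has exactly $\prod_im_i$ solutions
$\mu$. They tend to $0$ as $\im s\to\infty$. At each of them, all $c_i$
are non-zero, so $C_\mu$ is nonsingular and the Jacobian matrix of the
system is invertible.

\begin{prop}\label{construct}
For each solution $\mu$, integration of
\begin{equation}\label{forms}
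\Big(\omega_1,\ \omega_2,\ \sum_{i\in I}m_i\eta_i\Big)
\end{equation}
defines a map $f:C_\mu\to X_s$ of class $\beta$. The induced map
\[ H^1(C_\mu,T_{C_\mu})\to H^1(C_\mu,f^*T_{X_s}) \]
is injective.
\end{prop}

We call $f$, and each of its translates, a {\em standard map} with
label $(I,m,\mu)$.

\begin{proof}
By the symmetry of the period matrix, the periods of $\sum m_i\eta_i$
along $\alpha'_1,\alpha'_2$ form the vector $\sum m_ib_i=da$. Hence the
periods of \eqref{forms} are
\[ \alpha_j\mapsto e_j\,,\quad \alpha'_j\mapsto e'_j\,,\quad
\gamma_i\mapsto m_ie_3\,,\quad \gamma'_i\mapsto n_ie'_3+r_ie_3 \]
with $r_i\in\BZ$. They lie in $\Lambda$, so $f$ is defined. Its class is
$\beta$ by \eqref{class}.

Let $v\in H^1(T_{C_\mu})=T_\mu M_I$ lie in the kernel. Then $v$ has zero
cup product with each of the three forms \eqref{forms}. The derivative
of the period matrix along $v$ is given by cup product with $v$. Hence
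the derivatives of $T$, $b_i$, and $\sum_kS_{ik}m_k$ along $v$ vanish.
As the Jacobian matrix of \eqref{eqs} is invertible, $v=0$.
\end{proof}

\section{Classification of curves}\label{sec3}

\subsection{Overview}
The main step towards Theorem~\ref{main} is the following converse to
the construction.

\begin{prop}\label{classify}
For $\im s\gg 0$, every effective $1$-cycle of class $\beta$ on $X_s$ is
a nonsingular curve with multiplicity $1$, embedded by a standard map.
\end{prop}

Consider a sequence $s_\nu$ with $\im s_\nu\to\infty$ and arbitrary
effective cycles $Z_\nu$ of class $\beta$ on $X_{s_\nu}$. It is enough
to prove the conclusion along a subsequence. We do so in
Sections~\ref{limit}--\ref{winding}, passing to subsequences without
change of notation.

\subsection{The limit cycle}\label{limit}
The $Z_\nu$ lie in a compact subset of $\CX$ and have constant volume.
By Bishop's compactness theorem \cite{Bi}, \cite[Section 16]{Chirka}, we
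may assume that they converge to an effective $1$-cycle $Z$ in the
central fiber. The convergence holds both for the currents and for the
supports. Let $W_\nu$ and $W$ be the preimages of $Z_\nu$ and $Z$ in
$\CY$. We write $|W|$ for the support of $W$.

\begin{lemma}\label{horizontal}
The irreducible components of $W$ not contracted by $\pi$ form a single
orbit $H_j=\psi^j(H_0)$, $j\in\BZ$, and have multiplicity $1$. After a
translation, $\pi$ maps $H_j$ isomorphically onto $B+ja$. The fibers of
$\pi:|W|\to A$ are compact.
\end{lemma}

\begin{proof}
Each component of $W$ lies in one of the $\BP^1$-bundles of $\CY_0$ and
is therefore compact. The components form finitely many free orbits
under $\psi$, one for each component of $Z$.

By (A1), a component $H$ which is not contracted satisfies
$\pi_*[H]=k\theta$ with $k\geq 1$, so $\int_H\theta=2k$. On the other
hand, $\int_Z\theta=2$ by \eqref{two}. Hence there is exactly one orbit
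of such components, its multiplicity is $1$, and $k=1$. Thus $\pi$ maps
$H_0$ birationally onto a translate of the nonsingular curve $B$, and
so isomorphically. Translations of $z$ act on $\CY$ and commute with
$\psi$. We use one of them to arrange $\pi(H_0)=B$.

Since $a$ has infinite order, each orbit of contracted components has
at most one member over a given point of $A$. By (A2), at most two of
the $H_j$ pass over the point. The last claim follows.
\end{proof}

\subsection{Local structure}
We have no information yet about the contracted components of $W$ or
their multiplicities. The next result does not require any.

\begin{lemma}\label{local}
Let $K$ be a connected component of the fiber of $\pi:|W|\to A$ over a
point $x$. Then $K$ meets one or two of the curves $H_j$. There are
arbitrarily small neighborhoods $V$ of $K$ in $\CY$ such that, for large
$\nu$, the cycle $W_\nu\cap V$ is reduced and has one of the following
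forms.
\begin{enumerate}
\item[(a)] $K$ meets only $H_j$, and $W_\nu\cap V$ is a disc. It is
embedded by $\pi$, and its image converges smoothly to a disc around
$x$ in $B+ja$.
\item[(b)] $K$ meets $H_j$ and $H_{j'}$, and $W_\nu\cap V$ is the union
of two discs as in \textup{(a)}, one for $j$ and one for $j'$. The discs
are allowed to meet.
\item[(c)] $K$ meets $H_j$ and $H_{j'}$, and $W_\nu\cap V$ is an
annulus. It is embedded by $\pi$, and its image is a smoothing of the
node of $(B+ja)\cup(B+j'a)$ at $x$ which converges to the node.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{horizontal}, the fiber over $x$ is a compact analytic set.
Choose a small relatively compact open neighborhood $V'$ of $K$ whose
closure misses the other components of the fiber. The compact set
$\pi(|W|\cap\partial V')$ does not contain $x$. Let $U$ be a small bidisc
around $x$ whose closure misses this set, and put
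\[ V=V'\cap\pi^{-1}(U)\,. \]
By convergence of supports, $\overline U$ also misses
$\pi(|W_\nu|\cap\partial V')$ for large $\nu$. Hence $|W|\cap V$ and
$|W_\nu|\cap V$ are proper over $U$, and we have convergence of
effective divisors on $U$,
\[ D_\nu=\pi_*(W_\nu\cap V)\ \longrightarrow\ D=\pi_*(W\cap V)\,. \]
Contracted components do not contribute to $D$. For small $U$, the
divisor $D$ is therefore the reduced union of those $(B+ja)\cap U$ for
which $H_j$ meets $K$.

The fibers of $|W_\nu|\cap V\to U$ are compact analytic subsets of
$\BC^*$. Hence the map is finite, and {\em no} component of
$W_\nu\cap V$ is lost in $D_\nu$. Since the points of $K$ are limits of
points of $W_\nu$, the divisors $D_\nu$ contain points tending to $x$.
Thus $x\in D$, and $K$ meets some $H_j$. By (A2), $D$ is nonsingular or
has an ordinary node at $x$.

Choose the coordinates $(\zeta_1,\zeta_2)$ and the radii of $U$ so that
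$D$ is defined by a Weierstrass polynomial in $\zeta_2$ of degree $1$ or
$2$ respectively. After shrinking $U$ slightly, the $D_\nu$ are defined
by monic polynomials of the same degree, with uniformly convergent
holomorphic coefficients. In degree $1$, the divisor $D_\nu$ is a graph.
In degree $2$, it has an equation
\[ \big(\zeta_2-h_\nu(\zeta_1)\big)^2=\delta_\nu(\zeta_1)\,, \]
where the limit of $\delta_\nu$ has a double zero at the origin and no
other zero. If $\delta_\nu$ has a double zero, then $D_\nu$ is the union
of two distinct graphs converging to the two branches. Otherwise
$\delta_\nu$ has two simple zeros, and $D_\nu$ is a nonsingular annulus.

In every case, $D_\nu$ is reduced with nonsingular components. So
exactly one component of $W_\nu\cap V$ lies over each component of
$D_\nu$, and it has multiplicity $1$ and degree $1$. A finite map of
degree $1$ from a reduced irreducible curve to a nonsingular curve is
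an isomorphism.
\end{proof}

\subsection{The stable limit}\label{stable}
Call $K$ {\em special} if it contains a singular point of $|W|$. Modulo
$\psi$, there are finitely many special $K$. Every other $K$ is a single
point of one $H_j$, by Lemma~\ref{local}.

Choose disjoint neighborhoods of the special $K$ as in
Lemma~\ref{local}, compatibly with $\psi$. The rest of $|W|$ is compact
modulo $\psi$, so it is covered by finitely many neighborhoods of type
(a) and their images under $\psi^{\BZ}$. For large $\nu$, all of these
neighborhoods together cover $W_\nu$. We may assume that the type of
each is independent of $\nu$. A component $K$ of type (c) will be
called a {\em neck}.

Every $\psi$-orbit of necks has a unique member which meets $H_0$ and
some $H_n$ with $n>0$. This member lies over a point
$p'\in B\cap(B+na)$, and it is determined by the element
\[ (p'-na,\,p')\in\mathcal P_n\,. \]
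Let $I\subset\mathcal P$ be the finite set of elements so obtained.

The local descriptions now give a global one. The cycle $W_\nu$ is
reduced, and its normalization $\widetilde W_\nu$ is obtained, as a
smooth surface, from $\bigsqcup_jH_j$ by replacing two discs with an
annulus at each neck. Let $\Sigma\subset B$ be the complement of small
open discs around the points $p_i,p'_i$ for $i\in I$. Composing $\pi$
with the retraction of a tubular neighborhood of $B\subset A$ identifies
the part of $\widetilde W_\nu$ along $H_0$ with $\Sigma$. We obtain
smooth embeddings
\[ \iota_\nu:\Sigma\to\widetilde W_\nu \]
such that $\pi\circ\iota_\nu$ converges smoothly to the inclusion
$\Sigma\subset A$. The annulus of the neck $i$ joins the boundary circle
of $\iota_\nu(\Sigma)$ at $p'_i$ to the boundary circle of
$\psi^{n_i}\iota_\nu(\Sigma)$ at $p_i$.

After dividing by $\psi$, we see that $Z_\nu$ is reduced and
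irreducible. Its normalization
\[ f_\nu:C_\nu\to X_{s_\nu} \]
has genus $2+|I|$, and collapsing one circle in each annulus defines a
map $C_\nu\to B_I$. Since $\pi$ is a holomorphic immersion on
$\widetilde W_\nu$, the complex structures of the $C_\nu$ converge to
that of $B_I$, smoothly on compact subsets of the nonsingular locus.

This is the standard criterion for convergence of stable curves, see
\cite{Bers} and \cite[Section 13]{RS}. It provides points $\mu_\nu\to 0$
of $M_I$ and isomorphisms $C_\nu\cong C_{\mu_\nu}$. After adjusting by an
automorphism of $B_I$, the maps $\Sigma\to C_{\mu_\nu}$ induced by
$\iota_\nu$ converge in the Kuranishi family to the inclusion
$\Sigma\subset B_I$. In particular, collapsing induces the
specialization map on homology, and we may use the notation of
Section~\ref{periods} on $C_\nu$.

\subsection{Proof of Proposition \ref{classify}}\label{winding}
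It remains to identify $f_\nu$ and to show that it is an embedding.

\vspace{6pt}
\noindent\emph{Step 1.} We compute $f_{\nu*}$ on $H_1$.

The cycle $\gamma_i$ lifts to a loop in $\CY$ whose projection to $A$
lies in a bidisc. The cycles $\alpha_j,\alpha'_j$ are, up to vanishing
cycles, represented in $\Sigma$. Hence
\[ f_{\nu*}\gamma_i=m_ie_3\,,\qquad f_{\nu*}\alpha_j=e_j+k_je_3\,,\qquad
f_{\nu*}\alpha'_j=e'_j+k'_je_3 \]
for integers $m_i,k_j,k'_j$ which may depend on $\nu$.

Up to vanishing cycles, $\gamma'_i$ follows the path \eqref{path} and
closes up through the annulus. Its lift to $\CY$ joins a point to its
image under $\psi^{n_i}$. So
\[ f_{\nu*}\gamma'_i=n_ie'_3+v_i+r_ie_3\,,\qquad
v_i\in H_1(A,\BZ)\,,\ r_i\in\BZ\,. \]
If the bidiscs are small and $\nu$ is large, the integral of $dz$ over
$\gamma'_i$ is close to $n_ia$ by \eqref{path}. Since $H_1(A,\BZ)$ is
discrete in $\BC^2$, we find $v_i=0$.

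Now $f_{\nu*}[C_\nu]=\beta$. Comparing coefficients in \eqref{class}
gives
\begin{equation}\label{degree}
k_j=k'_j=0\,,\qquad \sum_{i\in I}m_in_i=d\,.
\end{equation}
In particular, $I$ is not empty. A holomorphic form is determined by its
periods along the $\alpha_j$ and $\gamma_i$. Therefore
\begin{equation}\label{dz}
f_\nu^*(dz_1,dz_2,dz_3)=\Big(\omega_1,\ \omega_2,\ \sum_{i\in I}m_i\eta_i\Big)\,.
\end{equation}
The remaining periods yield, at the point $\mu_\nu$,
\begin{equation}\label{linear}
T=\tau\,,\qquad b_i=n_ia\,,\qquad \sum_{k\in I}S_{ik}m_k=n_is_\nu+r_i\,.
\end{equation}

\vspace{6pt}
\noindent\emph{Step 2.} We show that the $m_i$ are positive.

As $\mu_\nu\to 0$, the diagonal entries of $\im S$ tend to $+\infty$,
while the other entries stay bounded. Hence $(\im S)^{-1}\to 0$. The
imaginary part of the last equation of \eqref{linear} first gives
$\|m\|=o(\im s_\nu)$, and then
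\[ m_i\,\im S_{ii}=n_i\im s_\nu+O(\|m\|)>0 \]
for large $\nu$. By \eqref{degree}, $(I,m)$ is a weighted set of degree
$d$. We may assume that it is independent of $\nu$. By \eqref{dz} and
\eqref{linear}, $f_\nu$ is a standard map with label $(I,m,\mu_\nu)$.

\vspace{6pt}
\noindent\emph{Step 3.} We show that $Z_\nu$ is nonsingular.

By Lemma~\ref{local}, a singular point can arise only when the two discs
in a neighborhood of type (b) meet. Suppose this happens for infinitely
many $\nu$. Then there are a fixed $n\neq 0$ and points
$x_\nu,x'_\nu\in\Sigma$ such that $\iota_\nu(x'_\nu)$ and
$\psi^n\iota_\nu(x_\nu)$ have the same image in $\CY$.

Join $x_\nu$ to $x'_\nu$ by a path of bounded length in $\Sigma$. The
image of the path in $X_{s_\nu}$ is a loop of class
\[ ne'_3+v+re_3\,,\qquad v\in H_1(A,\BZ)\,,\ r\in\BZ\,. \]
Since $m$ is fixed, the forms \eqref{dz} are uniformly bounded on
$\Sigma$. Hence this class is a bounded vector of $\BC^3$. Its first two
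coordinates show that $v$ is bounded. The imaginary part of its third
coordinate is then $n\im s_\nu+O(1)$, which is unbounded. The
contradiction completes the proof. \qed

\subsection{Distinct labels}
By Proposition~\ref{classify}, applied to the cycle $f_*[C_\mu]$, every
standard map is an embedding for $\im s\gg 0$.

\begin{lemma}\label{distinct}
For $\im s\gg 0$, the images of standard maps with different labels are
not translates of each other.
\end{lemma}

\begin{proof}
Suppose that different labels $(I,m,\mu_\nu)$ and $(I',m',\mu'_\nu)$
give translates along a sequence with $\im s_\nu\to\infty$. We obtain
isomorphisms
\[ h_\nu:C_{\mu_\nu}\to C_{\mu'_\nu} \]
which match the forms \eqref{forms}. The space of isomorphisms between
the two Kuranishi families is finite and unramified over
$M_I\times M_{I'}$ \cite[Theorem 1.11]{DM}. So a subsequence converges to
an isomorphism $h:B_I\to B_{I'}$ preserving $\omega_1$ and $\omega_2$.

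The induced automorphism of $B$ acts trivially on $H^0(B,K_B)$ and is
therefore the identity. Hence $I=I'$ and $h$ is the identity. By
universality of the Kuranishi family, $\mu_\nu=\mu'_\nu$ and $h_\nu$ is
the identity for large $\nu$. The third form in \eqref{forms} then gives
$m=m'$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}
Let $(\tau,a)$ be admissible, and let $\im s\gg 0$. Part (i) holds for
$X=X_s$ by Proposition~\ref{classify}. For a curve $C$ of class $\beta$,
the normal bundle sequence gives
\begin{equation}\label{normal}
0\to T_0X\to H^0(C,N_{C/X})\to H^1(C,T_C)\to H^1(C,T_X|_C)\,.
\end{equation}
Part (ii) follows from Proposition~\ref{construct} and
Lemma~\ref{pullback}. By Proposition~\ref{classify} and
Lemma~\ref{distinct}, translation classes of curves correspond
bijectively to labels. Part (iii) follows from \eqref{sum}.

We now pass to the general pair. Let $\mathcal A=\BH_3/\Gamma$ be a fine
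moduli space of pairs of type $(1,1,d)$ with level structure. The
effective cycles of class $\beta$ are parameterized by a relative Chow
variety of finite type over $\mathcal A$. The nonsingular connected
curves of genus $g$ satisfying (ii) form a constructible subset. In a
fiber where (i) and (ii) hold, the translation classes are the connected
components. Hence the locus $\mathcal A^\circ\subset\mathcal A$ where
(i)--(iii) hold is constructible.

Suppose $\mathcal A^\circ$ lies in a proper closed subvariety, and let
$R\subsetneq\BH_3$ be the preimage of the subvariety. For admissible
$(\tau,a)$, the analytic set $R$ contains the points $(\tau,a,s)$ with
$\im s\gg 0$, and so it contains the entire half plane over $(\tau,a)$.
By Lemma~\ref{dense}, $R=\BH_3$, a contradiction. Therefore
$\mathcal A^\circ$ contains a dense Zariski open set. \qed

\section{Applications}\label{sec4}

\subsection{Overview}
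We prove Corollary~\ref{genera} and Theorems~\ref{moduli} and
\ref{four}. Isogenies of a fixed degree define finite correspondences
between the moduli spaces of pairs. Hence, if $(X,\beta)$ is general,
we may also take the pairs related to it by such isogenies to be
general.

\subsection{Proof of Corollary \ref{genera}}
The sum of the $g-2$ smallest terms of the sequence $1,1,2,2,3,3,\dots$
is $\lfloor(g-1)^2/4\rfloor$. This is the least degree of a weighted set
with $g-2\geq 1$ elements. Every larger degree is reached by raising a
weight $m_i$ with $n_i=1$. For $g=2k+2$ and $d=k(k+1)$, the only
weighted set is $\mathcal P_1\cup\dots\cup\mathcal P_k$ with all weights
$1$. Part (i) follows from \eqref{sum}.

For (ii), write $\beta=\sum_k d_k\,e_k\wedge e'_k$ in a basis of
$\Lambda$. Replacing $e_1,e_2$ by $d_1e_1,d_2e_2$ gives an isogeny
$X'\to X$ and a class of type $(1,1,d_3)$ on $X'$ which pushes forward to
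$\beta$. The curves in that class have trivial stabilizers, so they map
birationally to their images. The maps remain rigid modulo translation
because the isogeny is \'etale.

For (iii), let $f:C\to X$ be the normalization of an isolated curve, and
let $(X',\beta)$ be a small deformation of $(X,\beta)$. The subspace
\[ V'=f^*H^{1,0}(X')\subset H^1(C,\BC) \]
has dimension $3$, and it is isotropic because $\beta$ is a Hodge class
on $X'$. A deformation $C'$ of $C$ admits a map to $X'$ inducing $f_*$
exactly when $V'\subset H^{1,0}(C')$. The Lagrangian subspaces
containing $V'$ form a submanifold of codimension $3g-3$ in the
Lagrangian Grassmannian. We thus have $3g-3$ equations, depending
holomorphically on $X'$, on a space of dimension $3g-3$. An isolated
solution of such a system persists under perturbation. Distinct
translation classes remain distinct, by the properness of the space of
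isomorphisms used in Lemma~\ref{distinct}. Now take $X'$ general and
apply Theorem~\ref{main}. \qed

\subsection{Proof of Theorem \ref{moduli}}
By Theorem~\ref{main}, the natural morphisms from right to left in (i)
are bijective on points and preserve automorphism groups. We compare
the deformations over Artin rings. Let $C$ be one of the curves, with
genus $h$ and normal bundle $N$.

A stable map $f:C'\to C$ of degree $1$ satisfies
$f_*\CO_{C'}=\CO_C$, and so
\[ H^0(C',f^*N)=T_0X\,. \]
Let $R'\to R$ be a small extension with ideal $\mathfrak a$. Consider a
deformation of $f:C'\to X$ over $R'$ whose restriction to $R$ factors
through $C+x$ for some $x\in X(R)$. Given a lift $x'\in X(R')$, the
obstruction to factoring through $C+x'$ lies in
$H^0(f^*N)\otimes\mathfrak a$. Changing the lift by an element of
$T_0X\otimes\mathfrak a$ changes the obstruction by the same element, up
to sign. So the obstruction vanishes for exactly one lift. The first
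isomorphism follows by induction.

The sheaf of a stable pair supported on $C$ is a line bundle on $C$. A
flat deformation of the sheaf is locally cyclic, and hence is a line
bundle on a flat deformation of $C$. The latter is a translate of $C$ in
a unique way, and the section defines a relative effective divisor on
it. This proves the second isomorphism.

Part (ii) follows from (i), from \eqref{defn}, and from Macdonald's
formula \cite{Mac},
\[ \sum_{k\geq 0}E(\Sym^kC)\,y^{k+1-h}
=y^{1-h}\,\frac{(1-t_1y)^h(1-t_2y)^h}{(1-y)(1-t_1t_2y)}\,. \]

The Behrend function of $\Sym^kC$ is $(-1)^k$. Hence $C$ contributes
\[ y^{1-h}(1+y)^{2h-2}=\big(2\sin(u/2)\big)^{2h-2} \]
to the series of reduced stable pairs invariants. For abelian
threefolds, these invariants equal the $\DT_{n,\beta}$ by \cite{OS2}. We
obtain the second equality of (iii).

For the first, let $\varpi$ be the universal curve over
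$X\times\Mbar_g(C,1)$, and let $f$ be the universal map to $C$. The
normal bundle sequence compares the obstruction theories of maps to $C$
and to $X$. The sheaf $\varpi_*f^*N$ is trivial of rank $3$ and accounts
for the factor $X$. The excess obstruction bundle is
$Q=R^1\varpi_*f^*N$, of rank $3+2(g-h)$.

The reduced class is defined by the cosections attached to
$H^0(X,\Omega_X^2)$, which together surject onto $\CO^{\oplus 3}$
\cite[Section 1.4]{BOPY}. Holomorphic $2$-forms restrict to zero on $C$,
so the surjection factors through $Q$. The reduced class is therefore
the Euler class of the kernel of $Q\to\CO^{\oplus 3}$, capped with
$[X]\times[\Mbar_g(C,1)]^{\mathrm{vir}}$. The contribution of $C$ to
$\mathsf N_{g,\beta}$ is
\[ \int_{[\Mbar_g(C,1)]^{\mathrm{vir}}}
c_{2(g-h)}\big({-R\varpi_*f^*N}\big)\,. \]
The integral depends on $N$ only through its rank $2$ and its degree
$2h-2$. By Pandharipande's evaluation of degenerate contributions
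\cite{P}, it is the coefficient of $u^{2g-2}$ in
$(2\sin(u/2))^{2h-2}$. \qed

\subsection{Proof of Theorem \ref{four}}
A map $f:C\to X$ of class $\beta$ from a nonsingular curve induces a
homomorphism $\widehat X\to\Jac(C)$ which pulls the theta class back to
$\widehat\beta$. Its kernel $H$ is an isotropic subgroup of
$K(\widehat\beta)$. We call $f$ {\em minimal} if $H=0$, or equivalently,
if $f$ is surjective on $H_1$.

For any isotropic $H$, the class $\widehat\beta$ descends to a unique
polarization of $\widehat X/H$, whose kernel is $H^\perp/H$. Let
$(X_H,\beta_H)$ be the dual pair, with its isogeny $X_H\to X$. Up to
translation, maps to $X$ of class $\beta$ with kernel $H$ correspond
bijectively to minimal maps to $X_H$ of class $\beta_H$.

Let $C$ have genus $4$. Then $\widehat X/H\subset\Jac(C)$ is
complementary to an elliptic curve, so its type is $(1,1,e)$ for some $e$
\cite[Corollary 12.1.5]{BL}. Theorem~\ref{main} applies to $X_H$. In
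particular, $C$ is embedded in $X_H$ with trivial stabilizer, and $f$ is
birational onto its image. Let $\pp'(e)$ be the number of translation
classes of minimal genus $4$ maps to a general pair of type $(1,1,e)$.
Part (i) will follow from the equality $\pp'=\pp$.

Write $\sigma_k(d)=\sum_{m|d}m^k$. For $\beta$ of type $(1,1,d)$, we have
$K(\widehat\beta)=(\BZ/d)^2$. For $e\,|\,d$, this group has
$\sigma_1(d/e)$ subgroups of order $d/e$, and all of them are isotropic.
Therefore
\begin{equation}\label{conv}
\nn_{4,d}=\sum_{e|d}\sigma_1(d/e)\,\pp'(e)\,.
\end{equation}
With $a_n=q^n/(1-q^n)^2$, the coefficient of $\xi^2$ in \eqref{defn} is
$2(\sum a_n)^2-\sum a_n^2$. We have the classical identities
\begin{align*}
\Big(\sum_n a_n\Big)^2&=\sum_d\frac{5\sigma_3(d)+(1-6d)\sigma_1(d)}{12}\,q^d\,,\\
\sum_n a_n^2&=\sum_d\frac{\sigma_3(d)-\sigma_1(d)}{6}\,q^d\,.
\end{align*}
They give
\[ \nn_{4,d}=\frac{2\sigma_3(d)+(1-3d)\sigma_1(d)}{3}\,. \]
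Inverting \eqref{conv} by Dirichlet series, we find
\[ \sum_{e\geq 1}\frac{\pp'(e)}{e^{r}}
=\frac23\,\frac{\zeta(r-3)}{\zeta(r-1)}+\frac13
-\frac{\zeta(r-2)}{\zeta(r)}\,. \]
The coefficients of $\zeta(r-2)/\zeta(r)$ are
$e^2\prod_{\ell|e}(1-\ell^{-2})$. Hence $\pp'=\pp$.

For (ii), write the general polarized threefold as
$(\widehat X,\widehat\beta)$. Its automorphism group is $\{\pm1\}$. A
minimal map $C\to X$ gives the cover $C\to\Jac(C)/\widehat X$ of degree
$d$, and every cover with Prym variety $\widehat X$ arises in this way.
Isomorphism classes of covers thus correspond to orbits of $\pm 1$ on
the $\pp(d)$ translation classes. We show that the action is free for
$d\geq 3$.

If $-C$ is a translate of $C$, then $C$ has an involution acting by $-1$
on $H^0(X,\Omega_X)$. The quotient has genus $0$ or $1$. In genus $1$,
$\widehat X$ is the Prym variety of the double cover, which forces
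$d=2$. In genus $0$, the curve $C$ is hyperelliptic, so the
multiplication map
\[ H^0(X,\Omega_X)\otimes H^0(C,K_C)\to H^0(C,K_C^2) \]
is not surjective. It is dual to the last map of \eqref{normal}, and we
contradict Theorem~\ref{main}\,(ii). \qed

For the types $(1,2,2)$ and $(1,3,3)$, part (i) gives $15\cdot 1=15$ and
$40\cdot 8=320$ curves. Both numbers agree with the coefficient of
$(2\sin(u/2))^6$ predicted by \cite[Conjecture C]{BOPY}.

\subsection{Limits of finiteness}
Theorem~\ref{main} does not extend to all primitive classes. Double
covers of genus $2$ curves with four branch points have $7$ moduli, and
their Prym varieties dominate the $6$-dimensional moduli space of type
$(1,2,2)$, see \cite{FNS}. A general pair of type $(1,2,2)$ therefore
carries infinitely many translation classes of genus $5$ curves.

Nor does it extend to all pairs of type $(1,1,d)$, by an example of
Pirola \cite{Pi}. Cyclic triple covers of genus $1$ curves with three
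branch points have $3$ moduli. Their Prym varieties have type $(1,1,3)$
and an automorphism of order $3$ with eigenvalue multiplicities $(2,1)$,
so they have at most $2$ moduli. The dual threefolds carry infinitely
many translation classes of genus $4$ curves of type $(1,1,3)$.

\end{document}
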